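\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\Alt}{\operatorname{A}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[Polynomials that cannot be simplified]{Polynomials that cannot be simplified
and a dimension theorem for $\Alt_n$-varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

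\begin{abstract}
Reichstein and Youssin showed that no Tschirnhaus transformation reduces
$x^n+a_mx^{n-m}+\dots+a_n$ to fewer than $n-m$ parameters, provided that
$m\ge n/2$. We prove the same exact result for all $m\ge n/(\log n)^{1/25}$,
when $n$ is large.

In place of fixed points of abelian subgroups we use a global obstruction.
It rests on a lower bound for the dimension of a rationally connected variety
with an action of $\Alt_n$, which we derive from the heat flow of a
K\"ahler--Einstein metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero and let $1\le m\le n-1$. Take
independent variables $a_m,\dots,a_n$, and set $F=k(a_m,\dots,a_n)$ and
$E=F[x]/(f)$, where
\[ f(x)=x^n+a_mx^{n-m}+\dots+a_{n-1}x+a_n\;. \]
A Tschirnhaus transformation replaces $f$ by the minimal polynomial of another
generator of $E/F$. Denote by $\tau(n,m)$ the smallest transcendence degree over
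$k$ of the field generated by the coefficients of such a polynomial. Rescaling
$x$ gives $\tau(n,m)\le n-m$. Reichstein and Youssin
\cite[Theorems 1.4 and 9.1]{RY} proved that equality holds if $m\ge n/2$.
We extend this equality to all but a vanishing proportion of the values of $m$.

\begin{thm}[Section~\ref{sect8}]\label{thm1.1}
There is an absolute constant $n_0$ such that for $n\ge n_0$
\[ \tau(n,m)=n-m\qquad\text{whenever}\qquad \frac{n}{(\log n)^{1/25}}\le m\le n-1\;. \]
For all smaller $m$ we have $\tau(n,m)\ge n-n/(\log n)^{1/25}$.
\end{thm}

The proof in \cite{RY} applies the main lower bound of that paper: a smooth
point fixed by an abelian subgroup of rank $r$ forces essential dimension
$\ge r$. The method has since led to the essential $p$-dimensions of all split
simple groups; see \cite{GOY}. However, it cannot take $\tau(n,m)$ above $n/2$,
and neither can any method that ignores extensions of degree prime to some $p$,
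because $\ed(\Sym_n;p)=[n/p]$ by \cite{MR}. The best published lower bound on
$\ed(\Sym_n)$ known to us is $[(n+1)/2]$ for $n\ge7$, due to Duncan \cite{Du};
it exceeds the bound of Buhler and Reichstein \cite{BR} by at most one.

Theorem~\ref{thm1.1} is a consequence of the following obstruction to
compressions, which does not refer to fixed points.

\begin{thm}[Section~\ref{sect8}]\label{thm1.2}
Let $n\ge n_0$ and let $P$ be a smooth complex complete intersection of
dimension $\ge 3$ in a projective space. Suppose $X$ is a generically free
$\Alt_n$-variety or $\Sym_n$-variety which is birational, as a variety, to $P$
or to $P\times\bbP^1$. Then
\[ \ed(X)\ge\min\Bigl(\dim P,\; n-\frac{n}{(\log n)^{1/25}}\Bigr)\;. \]
\end{thm}

We shall see that a compression of $X$ of dimension $<\dim P$ is rationally
connected. Most of the paper is therefore devoted to the next result.

\begin{thm}[Section~\ref{sect7}]\label{thm1.3}
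Let $n\ge n_0$. If $\Alt_n$ acts faithfully on a rationally connected complex
variety of dimension $d$, then $d>n-n/(\log n)^{1/25}$.
\end{thm}

The question of how large $n$ can be in terms of $d$ was studied by Esser, Ji
and Moraga \cite{EJM}. The bound of Koll\'ar and Zhuang \cite{KZ} on abelian
$p$-subgroups gives $d\ge n/4-O(1)$.

Informally, the proof runs as follows. We may assume that $\Alt_n$ acts by
isometries on a K\"ahler space of nonnegative Ricci curvature. Think of a point
$x$ of this space as a configuration of $n$ labelled particles, two of which are
close if some $3$-cycle moving both of them barely moves $x$. Under the heat flow
the labels are gradually forgotten, and the dimension limits the rate at which
this happens. If $d$ is appreciably smaller than $n$, then nearly all particles
lie in large clusters $B$ which are so tight that the whole group $\prod\Alt_B$
almost fixes $x$. This produces a complex representation of $\prod\Alt_B$ of
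dimension about $d$, in which nearly every factor acts nontrivially. That is
impossible.

One would like to know that $\tau(n,m)=n-m$ for all $3\le m\le n-1$ and $n\ge5$;
the case $m=3$ would give the conjectured equality $\ed(\Sym_n)=n-3$. We do not
prove this, and the exact value of $\tau(n,m)$ for $m<n/(\log n)^{1/25}$ is left
open. Rational connectedness alone cannot reach it: the first $m-1$ power sums
cut out a Fano subvariety of $\bbP^{n-1}$ of dimension $n-m$ whenever
$m(m-1)/2<n$. We have not computed $n_0$ or tried to optimize the exponent $1/25$.

We rely on the theorem of Guo, Song and Sturm \cite{GSS} that singular
K\"ahler--Einstein spaces are RCD spaces. Such structures were used to study
fundamental groups in \cite{FGSW}. Proposition~\ref{prop.var} is related to the
commutator estimates of Ambrosio and Trevisan \cite{AT}.
Proposition~\ref{prop.lin} borrows the idea of almost parallel gradients from
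Cheeger and Colding \cite{CC}, and that of extracting a true representation by
averaging from Gowers and Hatami \cite{GH}. Lemma~\ref{lem.rc} is probably known
to experts.

\section{Notation and terminology}

The following symbols keep their meaning throughout.
\[
\begin{array}{ll}
G & \text{the alternating group $\Alt_n$, acting on $[n]=\{1,\dots,n\}$}\\
\Alt_I & \text{the alternating group of $I\subset[n]$, trivial if $|I|\le2$}\\
L,\ \varepsilon,\ \Lambda & L=\log n,\quad \varepsilon=L^{-1/25},\quad \Lambda=L^3\\
\KL(\alpha\|\alpha') & \text{the relative entropy of two probability measures}\\
W_2 & \text{the quadratic Wasserstein distance}\\
\|Z\|,\ \|Z\|_1 & \text{the Hilbert--Schmidt norm and the trace norm of a matrix}\\
t_+ & \max(t,0)
\end{array}
\]

\subsection{Varieties} Varieties are irreducible and, until
Section~\ref{sect8}, complex. Compressions and the essential dimension $\ed(X)$
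are as in \cite{RY}. Thus, for a finite group, $\ed(X)$ is the least dimension of
a faithful variety which $X$ dominates by an equivariant rational map.

\subsection{Estimates} We write $A\lesssim B$, or $A=O(B)$, if the inequality
holds up to an absolute constant factor. From Section~\ref{sect4} on, $n$ is
larger than a suitable absolute constant. Note that $n^{-c\varepsilon}$ is then
smaller than any given power of $1/L$, for each fixed $c>0$.

\section{K\"ahler--Einstein models}\label{sect3}

\begin{prop}\label{prop.KE}
Let $n\ge5$ and let $d$ be the least dimension of a rationally connected variety
with a faithful $G$-action. Then $G$ acts faithfully on a klt Fano variety $X$ of
dimension $d$ which carries a $G$-invariant K\"ahler--Einstein metric.
\end{prop}

\begin{proof}
By equivariant resolution and the equivariant minimal model program (see
\cite{PS}) we may start with a $G$-Mori fiber space $X\to S$ of dimension $d$.
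The base and the general fiber are rationally connected, as klt Fano varieties are
rationally connected \cite{Za}. Since $G$ is simple, it acts faithfully on one of
the two. By minimality $S$ is a point, and $X$ is Fano.

Suppose $X$ is not K-polystable. By \cite[Theorem 1.1]{Zh} it is not
$G$-equivariantly K-polystable. The procedure of \cite{LX}, run equivariantly,
then gives a nontrivial $G$-equivariant special test configuration. Its central
fiber $X_0$ is a klt Fano variety with a faithful action of $G$ and a commuting
nontrivial action of $\bbC^*$. The subgroup of $G$ acting trivially on the
rational quotient $X_0/\bbC^*$ acts on the general orbit by translations, so it
is abelian and hence trivial. Thus $G$ acts faithfully on a rationally connected
variety of dimension $d-1$, a contradiction.

So $X$ has a K\"ahler--Einstein metric by \cite{LXZ}. By \cite[Section 5]{BBEGZ}
the group $\Aut(X)$ permutes such metrics transitively, and the stabilizers are
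maximal compact subgroups. One of them contains $G$.
\end{proof}

Fix such an $X$. Let $X^\circ$ be its smooth locus, $\mu$ the volume normalized
to have mass one, $J$ the complex structure, and $D=2d$. On $X^\circ$ we have
$\Ric\ge0$ and $\nabla J=0$. We shall use the following result.

\begin{thm}[{\cite[Corollary 1.2]{GSS}}]
The metric completion of $X^\circ$ is homeomorphic to $X$ and, with the measure
$\mu$, is a compact $\mathrm{RCD}(0,D)$ space.
\end{thm}

\subsection*{The heat flow}
Let $P_s=e^{s\Delta}$ and let $p_s(x,z)$ be its kernel. It is symmetric, positive,
Lipschitz, and smooth on $X^\circ\times X^\circ$. Put
$\nu_{x,s}=p_s(x,\cdot)\mu$, and write $\Var_{x,s}$ for the variance with respect
to this measure, summed over the components for vector-valued functions. We need
the following standard properties of $\mathrm{RCD}(0,D)$ spaces; see
\cite{AGS}, \cite{Sa}, \cite{BGL} and \cite{GM}.

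\smallskip
(H1) $|\nabla P_s\varphi|^2\le P_s|\nabla\varphi|^2$, and
$\Var_{x,s}\varphi=2\int_0^sP_r|\nabla P_{s-r}\varphi|^2(x)\,dr$, where the
integrand is nondecreasing in $r$. Hence
$2s|\nabla P_s\varphi|^2(x)\le\Var_{x,s}\varphi\le 2sP_s|\nabla\varphi|^2(x)$.

\smallskip
(H2) If $\varphi>0$ and $P_s\varphi(x)=1$ then
$s|\nabla P_s\varphi|^2(x)\le P_s(\varphi\log\varphi)(x)$.

\smallskip
(H3) $W_2(P_s\alpha,P_s\alpha')\le W_2(\alpha,\alpha')$ and
$\KL(P_s\alpha\|P_s\alpha')\le W_2(\alpha,\alpha')^2/4s$. Moreover,
$W_2(\alpha,\nu_{x,s})^2\le4s\KL(\alpha\|\nu_{x,s})$.

\smallskip
(H4) The Li--Yau inequality and the Laplacian comparison give
\begin{gather*}
\int\frac{|\nabla_zp_s|^2}{p_s}\,d\mu(z)\le\frac D{2s}\;,\qquad
\int \operatorname{dist}(x,z)^2\,d\nu_{x,s}(z)\le2Ds\;,\\
p_{s/2}(z,z)\le2^{D/2}e^{\operatorname{dist}(x,z)^2/2s}\,p_s(x,z)\;.
\end{gather*}

The metric has bounded local potentials, so the usual doubly logarithmic cutoff
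functions show that $X-X^\circ$ has capacity zero; see \cite{Be}. Consequently a
bounded, locally Lipschitz function on $X^\circ$ with square integrable gradient
lies in $W^{1,2}(X)$, and Brownian motion started in $X^\circ$ stays there.
It\^o's formula on $X^\circ$ then yields:

\smallskip
(H5) If $w_r(y)$ is bounded and smooth on $[0,s]\times X^\circ$ and
$(\partial_r+\Delta)w=q\ge0$, then $P_sw_s-w_0=\int_0^sP_rq_r\,dr$ on $X^\circ$.

\smallskip
From now on $x$ denotes a point of $X^\circ$. A bar, or the symbol $\bbE$, denotes
the mean over $x$ with respect to $\mu$. Until the end of Section~\ref{sect7} we
assume, for contradiction, that
\begin{equation}\label{e.assume}
d\le(1-\varepsilon)n\;.
\end{equation}

\section{The entropy of an orbit}\label{sect4}

For a subgroup $H\subset G$ let $p^H_s(x,z)=\avg_{h\in H}p_s(hx,z)$. This kernel
is symmetric and $H$-invariant in each variable. Define
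\begin{gather*}
a_H(x,s)=\int p_s\log\frac{p_s}{p^H_s}\,d\mu(z)\;,\qquad e_H=\log|H|-a_H\;,\\
I_H(x,s)=2s\int\frac{|\nabla_xp^H_s|^2}{p^H_s}\,d\mu(z)\;.
\end{gather*}
If $z$ is a random point with law $\nu_{x,s}$, then $e_H(x,s)$ is the conditional
entropy of $z$ given its orbit $Hz$. For $H\subset H'$,
\begin{equation}\label{e.rel}
e_{H'}-e_H=\log[H':H]-\KL(p^H_s\|p^{H'}_s)
\end{equation}
is the conditional entropy of $Hz$ given $H'z$. Relative entropy is jointly
convex and decreases under $P_t$. Therefore $w=e_{H'}-e_H$ is nondecreasing in
$s$, and
\begin{equation}\label{e.convex}
w(x,2s)\ge P_s[w(\cdot,s)](x)\;.
\end{equation}

\begin{lem}\label{lem.fisher}
(a) $I_H(x,s)$ is the maximum of
$2\|\nabla P_s\varphi(x)\|_1-\Var_{x,s}(\varphi)/2s$ over bounded $H$-invariant
maps $\varphi\colon X\to\bbR^D$.

\smallskip
(b) $0\le I_H\le I_{\{1\}}\le D$, and $I_H$ is nonincreasing in $s$.

\smallskip
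(c) Write $I=I_{\{1\}}$. For $s<s'$,
\[ P_{s'-s}[a_H(\cdot,s)](x)=a_H(x,s')+\int_s^{s'}P_{s'-r}[(I-I_H)(\cdot,r)](x)\,\frac{dr}{2r}\;. \]
In particular, $2s\,\overline{e_H}\,'(s)=\overline I(s)-\overline{I_H}(s)$.
\end{lem}

\begin{proof}
(a) Choose an orthonormal basis $v_1,\dots,v_D$ at $x$ and put
$\phi_a=2s\,\partial_{v_a}\log p^H_s(x,\cdot)$. These functions have mean zero and
total variance $2sI_H$, and
$\partial_{v_a}P_s\varphi_a(x)=\operatorname{Cov}(\phi_a,\varphi_a)/2s$. Hence
$2\tr\nabla P_s\varphi(x)\le I_H+\Var_{x,s}(\varphi)/2s$, with equality for
$\varphi=\phi$. Composing $\varphi$ with an orthogonal matrix turns the trace into
the trace norm.

(b) The inequalities follow from (a) and (H1). For $r<s$, replace $\varphi$ by
$P_{s-r}\varphi$ in (a). This does not change the gradient at $x$, and
$\Var_{x,r}(P_{s-r}\varphi)/2r\le\Var_{x,s}(\varphi)/2s$ by (H1).

(c) We have $a_H=\int p\log p-\int p^H\log p^H$. For fixed $z$, apply (H5) to
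$u\log u$, where $u$ is $p_{s'-r}(\cdot,z)$ or $p^H_{s'-r}(\cdot,z)$. Then
integrate over $z$.
\end{proof}

Set $\eta(s)=\overline{e_G}(s)/n$. As $s$ runs from $0$ to $\infty$, this function
increases from $0$ to $\log|G|/n=L-O(1)$. By Lemma~\ref{lem.fisher},
\begin{equation}\label{e.slope}
0\le s\,\eta'(s)\le d/n\le1-\varepsilon\;.
\end{equation}

The next inequality says that $e_H$ hardly depends on the point.

\begin{prop}\label{prop.var}
For every subgroup $H\subset G$,
\[ \Var_\mu\bigl(P_s[e_H(\cdot,s)]\bigr)\le2s\,\overline{e_H}\,'(s)\le D\;. \]
\end{prop}

\begin{proof}
Write $a=a_H(\cdot,s)$, $p=p_s$ and $\Phi=\log(p/p^H)$. Let
$Y=P_sa-\overline a$ and solve $\Delta f=Y$. Both $Y$ and $f$ are $H$-invariant.
For fixed $x$, the bilinear form
\[ B_x(u,v)=P_s\langle\nabla u,\nabla v\rangle(x)-\langle\nabla P_su,\nabla P_sv\rangle(x) \]
is positive semidefinite by (H1). We apply it to $f$ and $\varphi=\Phi(x,\cdot)$.

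The $H$-average of $p/p^H$ in the variable $z$ equals $1$. It follows that
$\int p\,\nabla_x\Phi\,d\mu(z)=0$, so that $\nabla a(x)=\nabla P_s\varphi(x)$.
For the same reason,
\[ P_s\langle\nabla f,\nabla\varphi\rangle(x)
=\int\langle\nabla f,\nabla_zp\rangle\,d\mu-\int\langle\nabla f,\nabla_zp^H\rangle\,d\mu=0\;. \]
Thus $\langle\nabla P_sf,\nabla a\rangle(x)=-B_x(f,\varphi)$. By the spectral
theorem,
\[ \bbE B_x(f,f)=\int(|\nabla f|^2-|\nabla P_sf|^2)\,d\mu\le2s\int Y^2d\mu\;. \]
By the symmetry of the kernels,
\[ \bbE B_x(\varphi,\varphi)\le\iint p\,|\nabla_z\Phi|^2
=\iint\Bigl(\frac{|\nabla_zp|^2}p-\frac{|\nabla_zp^H|^2}{p^H}\Bigr)
=\frac{\overline I-\overline{I_H}}{2s}\;. \]
The Cauchy--Schwarz inequality now gives
\[ \int Y^2d\mu=\int a\,\Delta P_sf\,d\mu=\bbE B_x(f,\varphi)
\le\Bigl(\int Y^2d\mu\Bigr)^{1/2}(\overline I-\overline{I_H})^{1/2}\;. \qedhere \]
\end{proof}

Let $\psi=\sqrt{p_s(x,\cdot)}\in L^2(\mu)$, and let $\varrho_H$ be the average
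over $h\in H$ of the orthogonal projections onto the lines $\bbC h\psi$. Its von
Neumann entropy is $S(\varrho_H)=-\tr\varrho_H\log\varrho_H$.

\begin{lem}\label{lem.weyl}
$S(\varrho_H)\le a_H(x,s)+2D$.
\end{lem}

\begin{proof}
Let $U(z)=\log\bigl(p_{s/2}(z,z)/p^H_s(x,z)\bigr)$. The operator
$\mathcal A=-\frac s2\Delta+U$ commutes with $H$. By the Golden--Thompson
inequality \cite{Si},
\[ \tr e^{-\mathcal A}\le\int p_{s/2}(z,z)e^{-U(z)}\,d\mu(z)=1\;. \]
The Gibbs variational principle therefore gives
$S(\varrho_H)\le\tr\varrho_H\mathcal A=\langle\psi,\mathcal A\psi\rangle$. Now
\[ \langle\psi,\mathcal A\psi\rangle=\frac s2\int|\nabla\psi|^2d\mu+a_H(x,s)
+\int\log\frac{p_{s/2}(z,z)}{p_s(x,z)}\,d\nu_{x,s}(z)\;. \]
By (H4) the first and last terms add up to at most $D/16+(D/2)\log2+D\le2D$.
\end{proof}

\section{Clusters}\label{sect5}

For $g\in G$ put $\rho_{x,s}(g)=W_2(\nu_{x,s},\nu_{gx,s})$. This function is
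subadditive in $g$, invariant under $g\mapsto g^{-1}$, and nonincreasing in $s$.

\begin{defn}
A $3$-cycle $c$ is \emph{$s$-small} at $x$ if $\rho_{x,s}(c)^2\le16Ls$. Labels
$i,j\in[n]$ are \emph{$s$-neighbors} at $x$ if they are equal or are both moved by
an $s$-small $3$-cycle. Let $\cN_i(x,s)$ be the set of $s$-neighbors of $i$, and
$N_i(x,s)$ its cardinality. A subset of $[n]$ is an \emph{$s$-cluster} at $x$ if
any two of its elements are joined in $[n]$ by a chain of at most three steps
between $s$-neighbors.
\end{defn}

The sets $\cN_i(x,s)$ grow with $s$, and $\cN_{gi}(gx,s)=g\cN_i(x,s)$. In
particular, the distribution of $N_i(\cdot,s)$ does not depend on $i$.

\begin{lem}\label{lem.cluster}
Let $s'\ge2s$.

\smallskip
(a) If $c$ is a $3$-cycle with $\langle\psi,c\psi\rangle\ge1/n$, where
$\psi=\sqrt{p_s(x,\cdot)}$, then $c$ is $s$-small.

\smallskip
(b) Every $3$-cycle $c$ supported on an $s$-cluster satisfies
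$\KL(\nu_{x,s'}\|\nu_{cx,s'})\lesssim Ls/s'$.

\smallskip
(c) Let $B$ be an $s$-cluster, $i\in B$, and let $H_0\subset G$ fix $B$
pointwise. For $H=H_0\times\Alt_{B-\{i\}}$ and $H'=H_0\times\Alt_B$ we have
$\KL(p^H_{s'}\|p^{H'}_{s'})\lesssim L^2s/s'$ at $x$.

\smallskip
(d) If $H=\prod\Alt_B$ for a family of disjoint $s$-clusters $B$, then
$a_H(x,s')\lesssim nL^2s/s'$.
\end{lem}

\begin{proof}
(a) Let $\alpha$ be the normalized geometric mean of $\nu_{x,s}$ and $\nu_{cx,s}$.
Its relative entropies with respect to these two measures add up to
$-2\log\langle\psi,c\psi\rangle\le2L$. Apply the last inequality of (H3) twice.

(b) The support of $c$ is covered by at most six $s$-small $3$-cycles whose
supports form a connected family. These generate the alternating group on the
union of their supports, so $c$ is a word of bounded length in them. Thus
$\rho_{x,s}(c)^2\lesssim Ls$, and (H3) applies.

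(c) We may assume $|B|\ge3$. The cosets of $H$ in $H'$ are represented by the
identity and by $3$-cycles $c$ supported on $B$. Thus $p^H$ is an average of the
measures $\nu_{hx}$, and $p^{H'}$ is an average of the measures $\nu_{chx}$, with
$h\in H$. Since $ch=hc'$ for a $3$-cycle $c'$ supported on $B$, part (b) shows
that the squared Hellinger distance between $\nu_{hx}$ and $\nu_{chx}$ is
$O(Ls/s')$. By convexity the same holds for $p^H$ and $p^{H'}$. Finally,
$p^H\le n\,p^{H'}$, and for such densities the relative entropy is at most $O(L)$
times the squared Hellinger distance.

(d) Add the labels one at a time and sum the estimates in (c).
\end{proof}

\begin{lem}\label{lem.partition}
For every $x$ and $s$ there is a partition of $[n]$ into $s$-clusters such that,
if $B_i$ denotes the part containing $i$,
\[ \frac1n\sum_i\bigl(\log N_i(x,s)-\log|B_i|\bigr)_+\le\log(2+L)\;. \]
\end{lem}

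\begin{proof}
Repeatedly remove a largest set of the form $\cN_j\cap R$, where $R$ is the set of
labels that remain. Fix $j$ and list the elements of $\cN_j$ in order of removal.
The $r$-th element from the end lies in a part of size at least $r$, so
$\sum_{i\in\cN_j}1/|B_i|\le1+L$. Summing over $j$ gives
$\sum_iN_i/|B_i|\le n(1+L)$. Now apply Jensen's inequality to $\log(1+t)$.
\end{proof}

The next proposition is a converse to Lemma~\ref{lem.cluster}(d).

\begin{prop}\label{prop.JM}
Let $H=\prod\Alt_B$ for any family of disjoint subsets $B\subset[n]$. Then
\[ a_H(x,s)\ge\sum_B\sum_{i\in B}\log\frac{|B|}{|\cN_i(x,s)\cap B|+4\sqrt{|B|}}-O(n)\;. \]
\end{prop}

\begin{proof}
We first show that the irreducible representation $V_\lambda$ of $\Sym_b$
satisfies
\begin{equation}\label{e.hook}
\dim V_\lambda\ge2^{-b}\,b!\Big/\prod_{u\in\lambda}\bigl(|\operatorname{ct}(u)|+2\sqrt b\bigr)\;,
\end{equation}
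where $\operatorname{ct}(u)$ is the content of the box $u$. Cut $\lambda$ into its
Durfee square, of side $r\le\sqrt b$, and the diagrams to the right of it and below
it. Count the standard tableaux in which the square is filled first. By the hook
formula their number is $(r^2)!\,(b-r^2)!\ge2^{-b}b!$ divided by the product of
the hook lengths of the three pieces. In the square, the hook lengths are at most
$2r$. In a row of length $l$ of the right-hand piece their product is at most
$\prod_{j=1}^l(j+r)$, while the $j$-th box of that row has content at least $j$ in
$\lambda$. The lower piece is treated in the same way. This proves
\eqref{e.hook}.

Now induce the representation $L^2(\mu)$ from $H$ to $\widetilde H=\prod\Sym_B$,
and view $\psi$ as a vector of the induced representation. Its orbit average
$\widetilde\varrho$ has entropy
$S(\varrho_H)+\log[\widetilde H:H]\le S(\varrho_H)+n$. Since $\widetilde\varrho$
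commutes with $\widetilde H$, this entropy is at least the mean of $\log\dim V$,
where each irreducible representation $V$ is weighted by the squared norm of the
$V$-isotypic component of $\psi$.

Order each $B$, and for $i\in B$ let $Y_i=\sum_{j\in B,\,j<i}(j\,i)$ be the
Jucys--Murphy element. These elements commute, and on $V_\lambda$ their joint
eigenvalues are the contents of $\lambda$, in some order \cite{OV}. The square
$Y_i^2$ is a sum of at most $|B|$ copies of the identity and of distinct
$3$-cycles on $B$ moving $i$. By Lemma~\ref{lem.cluster}(a),
\[ \langle\psi,Y_i^2\psi\rangle\le|B|+|\cN_i\cap B|^2+|B|^2/n
\le\bigl(|\cN_i\cap B|+2\sqrt{|B|}\bigr)^2\;. \]
Combine this with \eqref{e.hook}, Jensen's inequality and Lemma~\ref{lem.weyl}.
\end{proof}

\section{The number of neighbors}\label{sect6}

We now show that nearly every label has about $e^{\eta(s)}$ neighbors at scale $s$.

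\begin{lem}\label{lem.upper}
For all $s$, $\ \bbE\bigl(\log N_i(x,s)-\eta(s)\bigr)_+\lesssim\sqrt L$.
\end{lem}

\begin{proof}
For $i\in K\subset[n]$ put $h(i,K)=e_{\Alt_K}-e_{\Alt_{K-\{i\}}}$. This is the
entropy of $\Alt_{K-\{i\}}z$ given $\Alt_Kz$. It is nondecreasing in $K$. Indeed,
if $K\subset K'$ then conditioning on $\Alt_Kz$ instead of $\Alt_{K'}z$ lowers the
entropy of $\Alt_{K'-\{i\}}z$. Given $\Alt_Kz$, this orbit and $\Alt_{K-\{i\}}z$
determine each other, because $z$ almost surely has trivial stabilizer.

Let $K$ be a random set containing each label independently with probability $q$.
Let $h_i(x,s)$ be the expectation of $h(i,K\cup\{i\})$, and let
$\overline h(q,s)$ be its mean over $x$, which does not depend on $i$.
Differentiating the expectation of $\overline{e_{\Alt_K}}$ in $q$, we find
\[ \int_0^1\overline h(q,s)\,dq=\eta(s)\;. \]
Since $\overline h$ is nonnegative and nondecreasing in $q$, this gives
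$\overline h(q,s)\le\eta(s)/(1-q)$.

Put $\sigma=\Lambda s/2$ and
$\Theta(x,K)=P_\sigma[e_{\Alt_K}(\cdot,\sigma)](x)-\overline{e_{\Alt_K}}(\sigma)$.
By Proposition~\ref{prop.var}, $\bbE\,\Theta(x,K)^2\le D$ for each $K$. For fixed
$x$, apply Bessel's inequality to $\Theta(x,\cdot)$ and the $n$ orthogonal
functions $1_{i\in K}-q$ of the random set $K$. After averaging over $x$ we obtain
\begin{equation}\label{e.bessel}
nq(1-q)\,\bbE\bigl(P_\sigma[h_i(\cdot,\sigma)]-\overline h(q,\sigma)\bigr)^2\le D\le2n\;.
\end{equation}

By \eqref{e.convex} the difference $h_i(\cdot,2\sigma)-P_\sigma[h_i(\cdot,\sigma)]$
is nonnegative. Its mean is $\overline h(q,2\sigma)-\overline h(q,\sigma)$, whose
integral over $q$ is at most $1$ by \eqref{e.slope}. So we can choose
$q\in[L^{-1/2},2L^{-1/2}]$ for which this mean is at most $\sqrt L$. For this $q$
we have $\overline h(q,\sigma)\le\eta(s)+O(\sqrt L)$, again by \eqref{e.slope}.
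Together with \eqref{e.bessel} this shows that
\[ \bbE\bigl(h_i(x,\Lambda s)-\eta(s)\bigr)_+\lesssim\sqrt L\;. \]

Finally, $K_0=(K\cap\cN_i(x,s))\cup\{i\}$ is an $s$-cluster. By monotonicity,
\eqref{e.rel} and Lemma~\ref{lem.cluster}(c), at time $\Lambda s$ we have
$h(i,K\cup\{i\})\ge h(i,K_0)\ge\log|K_0|-1$. The expectation of $1/|K_0|$ is at
most $1/(qN_i)$. Hence $h_i(x,\Lambda s)\ge\log(qN_i(x,s))-1$, and the lemma
follows.
\end{proof}

\begin{prop}\label{prop.profile}
If $\eta(s)\ge\varepsilon L/4$ then
$\bbE\,|\log N_i(x,s)-\eta(s)|\lesssim L^{2/3}$.
\end{prop}

\begin{proof}
Let $\delta(s)=\bbE(\eta(s)-\log N_i(x,s))_+$. We claim that if $s\le s'$,
$\eta(s)\ge\varepsilon L/4$ and $\eta(s)\ge\frac34\eta(s')$, then
\begin{equation}\label{e.stage}
\delta(s)\le3\delta(s')+O(\sqrt L)\;.
\end{equation}
For very large $s'$ we have $N_i=n$, so $\delta(s')=0$. Any $s$ as in the
proposition is reached from there in $\log(1/\varepsilon)/\log(4/3)+O(1)$ steps.
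Hence \eqref{e.stage} gives $\delta(s)\lesssim\varepsilon^{-4}\sqrt L\le L^{2/3}$,
and Lemma~\ref{lem.upper} completes the proof.

To prove the claim, put $M=e^{\eta(s')}$. For each $x$ take the partition of
Lemma~\ref{lem.partition} at scale $s'$, and cut the parts of size $>M$ into pieces
of size between $M/3$ and $M$. Let $H=H(x)$ be the product of the alternating
groups of the resulting parts $B$. Since $\log|H|\ge\sum_i(\log|B_i|-2)$,
\[ \bbE\log|H|\ge n\bigl(\eta(s')-\delta(s')-O(\log L)\bigr)\;. \]
The function $e_G-e_H$ is nondecreasing in time, and
$e_H(x,\Lambda s')\ge\log|H|-n$ by Lemma~\ref{lem.cluster}(d). Therefore
\[ e_G(x,s)\le e_H(x,s)+e_G(x,\Lambda s')-\log|H|+n\;. \]
By Proposition~\ref{prop.JM}, $e_H(x,s)\le\sum_i\log(N_i(x,s)+4\sqrt M)+O(n)$.
Take means and use $\eta(\Lambda s')\le\eta(s')+3\log L$. With
$\xi=\max(\log N_i(x,s),\frac12\eta(s'))$, the result is
\[ \bbE(\eta(s)-\xi)\le\delta(s')+O(\log L)\;. \]
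As $\frac12\eta(s')\le\frac23\eta(s)$, Lemma~\ref{lem.upper} bounds
$\bbE(\xi-\eta(s))_+$ by $O(\sqrt L)$. Thus
$\bbE(\eta(s)-\xi)_+\le\delta(s')+O(\sqrt L)$. The same inequality between
$\eta(s')$ and $\eta(s)$ gives $(\eta(s)-\log N_i)_+\le3(\eta(s)-\xi)_+$, which
proves \eqref{e.stage}.
\end{proof}

Choose times $s_0<s_-<s_+$ with
\[ \eta(s_0)=\varepsilon L/4\;,\qquad\eta(s_-)=(1-\varepsilon/4)L\;,\qquad
\eta(s_+)=(1-\varepsilon/8)L\;. \]
By \eqref{e.slope},
\begin{equation}\label{e.gap}
s_-/s_0\ge n^{1+\varepsilon/2}\;.
\end{equation}
It is essential for what follows that the exponent is larger than $1$. We also need
to know that $\eta$ does not grow too slowly.

\begin{lem}\label{lem.growth}
$\log(s_+/s_-)\lesssim\varepsilon L\log L$.
\end{lem}

\begin{proof}
Fix a $3$-cycle $c$ and put $e=e_{\langle c\rangle}$ and $u=\overline e$. Let
$v(s)$ be the measure of the set of points at which $c$ is $s$-small. It does not
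depend on $c$, since all $3$-cycles are conjugate in $G$.

The entropy of a distribution $(\pi_1,\pi_2,\pi_3)$ is
$O(\sum_{a\ne b}\sqrt{\pi_a\pi_b})$. Hence $e(x,s)\lesssim\langle\psi,c\psi\rangle$,
and Lemma~\ref{lem.cluster}(a) gives
\begin{equation}\label{e.uv}
u(s)\lesssim v(s)+1/n\;.
\end{equation}
Counting $3$-cycles that move $i$, we have $v(s)\lesssim\bbE(N_i(x,s)/n)^2$. By
Lemma~\ref{lem.upper} it follows that $u(s_+)\to0$ as $n\to\infty$. On the other
hand, $e(x,\Lambda s)\ge1$ whenever $c$ is supported on an $s$-cluster, by
Lemma~\ref{lem.cluster}(d) and (c). By Proposition~\ref{prop.profile},
$N_i(x,s_-)\ge n^{1-\varepsilon/2}$ on a set of measure at least $1/2$. Counting
again, we get $u(\Lambda s_-)\gtrsim n^{-\varepsilon}$.

Let $s'=4\Lambda s$, and choose $\sigma\in[\Lambda s,2\Lambda s]$ with
$\sigma u'(\sigma)\le2(u(s')-u(s))$. If $c$ is $s$-small at $x$ then
$e(x,2\sigma)\ge1$. So one of the two nonnegative numbers
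$P_\sigma[e(\cdot,\sigma)](x)$ and $e(x,2\sigma)-P_\sigma[e(\cdot,\sigma)](x)$ is
at least $1/2$. By Proposition~\ref{prop.var} and Markov's inequality,
\[ v(s)\le4\bigl(u(\sigma)^2+2\sigma u'(\sigma)\bigr)+2\bigl(u(2\sigma)-u(\sigma)\bigr)\;. \]
With \eqref{e.uv} this gives $u(s)\lesssim1/n+u(s')^2+(u(s')-u(s))$. If
$\Lambda s_-\le s$ and $s'\le s_+$, then $u(s)$ is much larger than $1/n$ and
$u(s')$ is small. Hence $u(s')\ge(1+c_0)u(s)$ for an absolute constant $c_0>0$.
There can be only $O(\varepsilon L)$ such steps, each of logarithmic length
$O(\log L)$.
\end{proof}

\section{Clusters as obstructions}\label{sect7}

\subsection*{Linearization}
Put $\beta=1/(\varepsilon L)$, so that $\beta^{1/8}=\varepsilon^3$. The next
proposition is the only place where the complex structure is used.

\begin{prop}\label{prop.lin}
Let $H=\prod\Alt_B$ for a family of disjoint sets $B$ of size at least
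$n^{\varepsilon/8}$. Suppose $a_H(x,t_0)\le n^{-\varepsilon/9}$. Let
$t_1=t_0n^{\varepsilon/8}$ and $S\ge Lt_1$. Then there is a union $T$ of some of the
sets $B$ with the following properties, where $H_T=\prod_{B\subset T}\Alt_B$.

\smallskip
(a) $\sum_{B\not\subset T}|B|\le d+O(\varepsilon^3n)$.

\smallskip
(b) $P_r[I_{H_T}(\cdot,S-r)](x)\ge I(x,S)-O(\varepsilon^3n)$ for $t_1\le r\le S/L$.
\end{prop}

\begin{proof}
By Pinsker's inequality, for $r\ge t_0$ the measures $\nu_{hx,r}$ with $h\in H$, and
their average, are within total variation distance $O(n^{-\varepsilon/18})$ of one
another. We may thus pass freely between them when integrating a function bounded
by $n$ times a fixed power of $L$: the error is $O(n/L)$.

\smallskip
\emph{Step 1: almost parallel gradients.}
Let $\phi_a=2S\,\partial_{v_a}\log p_S(x,\cdot)$, as in Lemma~\ref{lem.fisher}(a).
By (H2), $\int\phi_a\,d\alpha\le2\sqrt{S\KL(\alpha\|\nu_{x,S})}$ for every
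probability measure $\alpha$. Dually,
$\int e^{\lambda\phi_a}d\nu_{x,S}\le e^{\lambda^2S}$ for all real $\lambda$. Let
$\varphi_a$ be the truncation of $\phi_a$ at height $\pm L\sqrt S$. The tails that
are removed have size $e^{-\Omega(L^2)}$. So, with $I_0=I(x,S)$,
\begin{equation}\label{e.start}
\|\nabla P_S\varphi(x)\|_1\ge I_0-1\;,\qquad\Var_{x,S}(\varphi)\le2SI_0\;.
\end{equation}
For $h\in H$ and $0\le r\le S/2$ let $Z^h_r=\nabla P_{S-r}(\varphi\circ h)$. We view
$Z_r^h(y)$ as a linear map $\bbR^D\to T_yX$, and write $Z_r=Z^1_r$. By (H1) and
\eqref{e.start}, $\|Z^h_r\|^2\le L^2D$ everywhere, and
$P_r\|Z_r\|^2(x)\le2I_0\le2D$. Hence $P_r\|Z^h_r\|^2(x)\lesssim n$ for $r\ge t_0$.

On $X^\circ$, Bochner's formula reads
$(\partial_r+\Delta)Z^h_r=\Ric\cdot Z^h_r$, where $\Delta$ is the connection
Laplacian. It has two consequences. First,
$(\partial_r+\Delta)\|Z^h\|^2\ge2\|\nabla Z^h\|^2$. By (H5),
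$\int_{t_0}^{t_1}P_r\|\nabla Z^h_r\|^2(x)\,dr\lesssim n$. As
$\log(t_1/t_0)=\varepsilon L/8$, there is a time $t\in[t_0,t_1]$ with
\begin{equation}\label{e.hess}
t\,\avg_{h\in H}P_t\|\nabla Z^h_t\|^2(x)\lesssim\beta n\;.
\end{equation}
Second, for $\zeta>0$ the function $\tr(\zeta+Z^{\mathsf T}Z)^{1/2}$ is convex and
orthogonally invariant. Its derivative in the direction $\Ric\cdot Z$ is
$\tr\bigl(\Ric\cdot Z(\zeta+Z^{\mathsf T}Z)^{-1/2}Z^{\mathsf T}\bigr)\ge0$. Applying
(H5) and letting $\zeta\to0$, we see that
\begin{equation}\label{e.nuclear}
r\longmapsto P_r\|Z_r\|_1(x)\quad\text{is nondecreasing.}
\end{equation}
The same holds for any average of the $Z^h_r$.

\smallskip
\emph{Step 2: a representation of $H$.}
Let $\kappa=\beta^{-1/6}$, and obtain $W^h$ from $Z^h_t$ by truncating the singular
values at $\kappa$. This is the nearest point projection onto a convex set of
matrices, so $\|\nabla W^h\|\le\|\nabla Z^h_t\|$. Also
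$\|Z^h_t-W^h\|_1\le\|Z^h_t\|^2/\kappa$. Consider the block matrix
\[ \Gamma(y)=\frac1{|H|}\Bigl(W^h(y)^{\mathsf T}(1+\sqrt{-1}\,J)\,W^{h'}(y)\Bigr)_{h,h'\in H}\;. \]
It is a positive semidefinite Hermitian operator on $\bbC[H]\otimes\bbC^D$ of norm
at most $2\kappa^2$. Its rank is at most $d$, the rank of $1+\sqrt{-1}\,J$.

Let $\nu$ be the $H$-average of $\nu_{x,t}$ and put $\Gamma_0=\int\Gamma\,d\nu$. Since
$H$ acts by holomorphic isometries, the $(h,h')$ block of $\Gamma(gy)$ is the
$(hg,h'g)$ block of $\Gamma(y)$. So $\Gamma_0$ commutes with the right regular
action $R$ of $H$. As $J$ is parallel, the Poincar\'e inequality in (H1) and
\eqref{e.hess} give
\[ \Xi:=\int\|\Gamma-\Gamma_0\|^2\,d\nu\lesssim\kappa^2\beta n=\beta^{2/3}n\;. \]

Let $V$ be the span of the eigenvectors of $\Gamma_0$ with eigenvalue at least
$\lambda=\beta^{1/4}$. This is a representation of $H$. Since $\Gamma_0$ is within
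distance $\sqrt\Xi$ of an operator of rank at most $d$,
\[ \dim V\le d+\Xi/\lambda^2\le d+O(\beta^{1/6}n)\;. \]
Let $T$ be the union of those $B$ for which $\Alt_B$ acts trivially on $V$. A
nontrivial irreducible representation of $\Alt_B$ has dimension at least $|B|-1$,
and the irreducible representations of $H$ are tensor products. Hence
$\dim V\ge\sum_{B\not\subset T}(|B|-1)$. This proves (a).

\smallskip
\emph{Step 3: invariant functions.}
Let $Q$ be the projection onto $V^\perp$ and $\omega=\tr Q\Gamma_0$. We have
$\tr Q\Gamma Q\le\sqrt d\,\|Q\Gamma Q\|$ at every point, and
$\|Q\Gamma_0Q\|^2\le\lambda\omega$. Thus
$\omega\le\sqrt d\,(\sqrt\Xi+\sqrt{\lambda\omega})$, and so
$\omega\lesssim\beta^{1/4}n$. For $g\in H_T$, the operator $R_g$ is trivial on $V$.
Therefore
\[ \avg_{h\in H}\int\|W^{hg}-W^h\|^2d\nu=\tr\,(R_g-1)^*\Gamma_0(R_g-1)\le4\omega\;. \]
Now average over $g\in H_T$. Since $H_T$ is normal in $H$ and $\nu$ is
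$H$-invariant, we get $\avg_{g\in H_T}\int\|W^g-W^1\|^2d\nu\le4\omega$.

Put $\varphi^T=\avg_{g\in H_T}\varphi\circ g$ and $Z^T_r=\nabla P_{S-r}\varphi^T$.
Then
\[ \int\|Z^T_t-Z_t\|_1\,d\nu\lesssim\sqrt{D\omega}+n/\kappa\lesssim\beta^{1/8}n=\varepsilon^3n\;. \]
Use \eqref{e.start}, and apply \eqref{e.nuclear} to $Z$ on $[0,t]$ and to $Z^T$ on
$[t,r]$. This gives
\[ P_r\|Z^T_r\|_1(x)\ge I_0-O(\varepsilon^3n)\qquad(t_1\le r\le S/L)\;. \]
On the other hand,
\[ \int\Var_{y,S-r}(\varphi^T)\,d\nu_{x,r}(y)\le\Var_{x,S}(\varphi^T)
\le\avg_{g\in H_T}\Var_{x,S}(\varphi\circ g)\le2S\bigl(I_0+O(n/L)\bigr)\;. \]
Part (b) follows on inserting $\varphi^T$ into Lemma~\ref{lem.fisher}(a) at the
points $y$ and integrating.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm1.3}}
By Proposition~\ref{prop.KE} it suffices to derive a contradiction from
\eqref{e.assume}.

\smallskip
\emph{Step 1: choice of scales.}
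Let $\ell=L^{3/4}$. Divide $[s_-,s_+]$ into intervals $[s,s']$ with
$\log(s'/s)=\ell$, discarding an incomplete one at the end. The total increase of
$\eta$ on $[s_-,s_+]$ is $\varepsilon L/8$, and it is at most $\ell$ on each
interval. By Lemma~\ref{lem.growth}, if $c_0>0$ is a small absolute constant and
\[ \theta=c_0\ell/\log L\;, \]
then $\eta(s')-\eta(s)\ge10\theta$ for at least $\varepsilon L/16\ell$ of the
intervals. The function $\overline I$ is nonincreasing with values in $[0,D]$. So
one of these intervals also satisfies
\begin{equation}\label{e.window}
\overline I(s)-\overline I(Ls')\lesssim\frac{n\ell}{\varepsilon L}\le\varepsilon^3n\;.
\end{equation}
Fix this interval and put $S=Ls'$.

\smallskip
\emph{Step 2: choice of a subgroup.}
For each $x$, take the partition of Lemma~\ref{lem.partition} at scale $s_0$, and
keep only the parts $B$ of size at least $n^{\varepsilon/8}$. By
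Proposition~\ref{prop.profile}, the mean proportion of labels discarded is
$O(L^{2/3}/\varepsilon L)=o(\varepsilon)$. Let $H=H(x)=\prod\Alt_B$ and
$t_0=s_0n^{1+\varepsilon/8}$. By Lemma~\ref{lem.cluster}(d),
\[ a_H(x,t_0)\lesssim L^2n^{-\varepsilon/8}\;. \]
By \eqref{e.gap}, $t_1=t_0n^{\varepsilon/8}\le s_-n^{-\varepsilon/4}$. Hence
Proposition~\ref{prop.lin} applies and yields a set $T=T(x)$. All these choices are
among finitely many objects and can be made measurably. By
Proposition~\ref{prop.lin}(a) and \eqref{e.assume},
\begin{equation}\label{e.T}
\bbE|T|\ge\varepsilon n/2\;.
\end{equation}
Let $y$ be a random point with law $\nu_{x,s'-s}$. Its law after averaging over $x$
is $\mu$. We estimate in two ways the expectation $\mathcal E$, over $x$ and $y$, of
$a_{H_{T(x)}}(y,s)$.

\smallskip
\emph{Step 3: an upper bound.}
Apply Lemma~\ref{lem.fisher}(c) to $H_T$. We have
$a_{H_T}(x,s')\le a_H(x,t_0)\le1$, and the part of the integral with $r>s'-t_1$ is
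$O(n)$. For $r\le s'-t_1$, Lemma~\ref{lem.fisher}(b) and
Proposition~\ref{prop.lin}(b) give
\[ P_{s'-r}[I_{H_T}(\cdot,r)](x)\ge P_{s'-r}[I_{H_T}(\cdot,S-s'+r)](x)\ge I(x,S)-O(\varepsilon^3n)\;. \]
The mean of $P_{s'-r}[I(\cdot,r)]$ is $\overline I(r)\le\overline I(s)$. By
\eqref{e.window},
\begin{equation}\label{e.up}
\mathcal E\lesssim\varepsilon^3n\ell\;.
\end{equation}

\smallskip
\emph{Step 4: a lower bound.}
We show that the labels in a set $B$ have drifted apart at $y$. Put
$\sigma=s'e^{-4\theta}$. By \eqref{e.slope}, $\eta(\sigma)\ge\eta(s)+6\theta$. Call a
label $i$ \emph{good at $x$} if $N_i(x,\sigma)\ge e^{\eta(s)+5\theta}$, and
\emph{good at $y$} if $N_i(y,s)\le e^{\eta(s)+\theta}$. By
Proposition~\ref{prop.profile}, each condition fails with probability
$O(L^{2/3}/\theta)=o(\varepsilon)$.

Fix $x$ and a label $i\in B$ which is good at $x$. For $j\ne i$ let $\pi_j$ be the
probability that $i$ is good at $y$ and $j\in\cN_i(y,s)$. Then
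$\sum_j\pi_j\le e^{\eta(s)+\theta}$. Hence $\pi_{j'}\le2e^{-4\theta}$ for some
$j'\ne i$ in $\cN_i(x,\sigma)$.

Let $j\in B-\{i,j'\}$. The set $B\cup\cN_i(x,\sigma)$ is a $\sigma$-cluster at $x$,
because the parts in Lemma~\ref{lem.partition} are subsets of sets of neighbors.
It supports a $3$-cycle $c$ which fixes $i$ and takes $j$ to $j'$. By
Lemma~\ref{lem.cluster}(b), the laws of $y$ and $cy$ differ in total variation by
$O(\sqrt L\,e^{-2\theta})\le e^{-\theta}$. Thus $\pi_j\le\pi_{j'}+e^{-\theta}$, and
so $\pi_j\le2e^{-\theta}$ for every $j\in B-\{i\}$.

Note that $\sqrt{|B|}\ge n^{\varepsilon/16}\ge4e^\theta$. By Markov's inequality,
outside an event of probability $O(e^{-\theta/2})$, either $i$ is not good at $y$ or
$|\cN_i(y,s)\cap B|\le e^{-\theta/2}|B|$. In the latter case the term indexed by
$i$ in Proposition~\ref{prop.JM}, applied to $H_T$ at the point $y$, is at least
$\theta/2-1$. Every term is at least $-\log5$. By \eqref{e.T},
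\[ \mathcal E\ge(\theta/2-1)\bigl(\bbE|T|-o(\varepsilon n)\bigr)-O(n)
\gtrsim\varepsilon n\ell/\log L\;. \]
Since $\varepsilon^2\log L\to0$, this contradicts \eqref{e.up} for large $n$. \qed

\section{Simplifying polynomials by Tschirnhaus transformations}\label{sect8}

\begin{lem}\label{lem.rc}
Let $P$ be a smooth complex complete intersection of dimension $\ge3$. If
$P\times\bbP^1$ dominates a variety $Y$ with $\dim Y<\dim P$, then $Y$ is rationally
connected.
\end{lem}

\begin{proof}
Let $Z$ be a smooth projective model of the maximal rationally connected quotient
of $Y$, and suppose $e=\dim Z>0$. By \cite{GHS}, $Z$ is not uniruled. So the map
$P\times\bbP^1\dashrightarrow Z$ contracts the lines $\{x\}\times\bbP^1$, and comes
from a dominant map $\pi\colon P\dashrightarrow Z$. This map is defined outside a
subset of codimension two.

By \cite{BDPP}, $K_Z$ is pseudoeffective, and hence so is the line bundle
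$\pi^*K_Z$ on $P$. By the Lefschetz theorem,
$\operatorname{Pic}P=\mathbb Z\cdot\mathcal O(1)$. Thus $\pi^*K_Z=\mathcal O(a)$ with
$a\ge0$, and this bundle has a nonzero section. Pulling back forms gives an
injection $\pi^*K_Z\to\Omega^e_P$, so $H^0(P,\Omega^e_P)\ne0$. As $0<e<\dim P$, this
contradicts the Lefschetz hyperplane theorem.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm1.2}}
Let $X\dashrightarrow Y$ be a compression with $\dim Y<\dim P$. By
Lemma~\ref{lem.rc}, $Y$ is rationally connected, and $\Alt_n$ acts faithfully on
it. By Theorem~\ref{thm1.3}, $\dim Y>(1-\varepsilon)n$. \qed

\subsection*{Proof of Theorem~\ref{thm1.1}}
Let $X_{m,n}\subset\mathbb A^n$ be the common zero locus of the first $m-1$ power
sums, with $\Sym_n$ permuting the coordinates. We use the following facts from
\cite[Section 9]{RY}. Their proofs there require only $1\le m\le n-1$.

\smallskip
(i) $\tau(n,m)\le n-m$.

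\smallskip
(ii) $X_{m,n}$ is an irreducible cone of dimension $n-m+1$, and its defining
equations have independent differentials away from the origin.

\smallskip
(iii) $\tau(n,m)=\ed(X_{m,n})$ over an algebraically closed field.

\smallskip
A Tschirnhaus transformation is defined over a finitely generated subfield of $k$,
which can be embedded in $\bbC$. For the lower bound we may therefore assume that
$k=\bbC$. We may also assume that $n-m\ge3$, since the remaining cases are covered
by \cite[Theorem 9.1]{RY}.

By (ii), the projectivization $P$ of $X_{m,n}$ is a smooth complete intersection of
dimension $n-m$, and $X_{m,n}$ is birational to $P\times\bbP^1$. By (iii) and
Theorem~\ref{thm1.2},
\[ \tau(n,m)\ge\min\bigl(n-m,\;(1-\varepsilon)n\bigr)\;. \]
If $m\ge\varepsilon n$, the minimum is $n-m$, and (i) gives equality. If
$m<\varepsilon n$, the minimum is $(1-\varepsilon)n$. \qed

\end{document}
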